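\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{itheorem}{Informal Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\T}{\mathsf{T}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Row}{\mathrm{Row}}
\newcommand{\Key}{\mathrm{Key}}
\newcommand{\Eval}{\mathrm{Eval}}
\newcommand{\LPN}{\mathrm{LPN}}
\DeclareMathOperator{\tr}{tr}
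\DeclareMathOperator*{\E}{\mathbb{E}}
\renewcommand{\epsilon}{\varepsilon}

\title{\bf Privately Releasing Conjunctions Is Hard\\ Even with Constant Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Is there an efficient, differentially private way to publish \emph{every} conjunction of $d$ binary attributes to within 1\%? Gupta, Hardt, Roth and Ullman showed how to do this for most conjunctions, and proved that polynomially many statistical queries cannot give \emph{vanishing} error on all of them. We prove lower bounds for every fixed error below $1/2$.
\begin{enumerate}
\item If learning parity with noise in dimension $n$ takes time $2^{n^{1-o(1)}}$, then every differentially private mechanism for this task takes time $d^{(\log d)^{\Omega(1)}}$, whatever the form of its output.
\item Unconditionally, the task has statistical query complexity $d^{(\log d)^{\Omega(1)}}$.
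\end{enumerate}
The same bounds hold for agnostically learning conjunctions, even if some conjunction has accuracy 99\% and the learner may output any hypothesis of accuracy 51\%.

All of these results come from a new upper bound. For a constant $\gamma>0$, the inner product modulo two of $n$-bit vectors is approximated by a union of $2^{O(n^{1-\gamma})}$ rectangles. In fact, its Arthur--Merlin communication complexity is $O(n^{1-\gamma})$.
\end{abstract}

\section{Introduction}

A database holds $N$ records, each a string of $d$ binary attributes. A \emph{monotone conjunction} query names a set of attributes and asks what fraction of the records have all of them. Such queries, also called marginals, are among the most common statistics published about a population. One would like to publish all $2^d$ of them at once, in a compact summary that satisfies differential privacy~\cite{DMNS06}. Given unlimited time, this can be done from $\poly(d)$ records~\cite{BLR08,HR10}. Blum, Ligett and Roth~\cite{BLR08} asked whether it can be done in polynomial time, and this became one of the main open problems in the area (see~\cite{Vad17}). The usual benchmark is an error of 1\% on each query~\cite{TUV12,CTUW14}.

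Gupta, Hardt, Roth and Ullman~\cite{GHRU11} approached the problem from both sides. They gave a polynomial-time mechanism with 1\% \emph{average} error under any product distribution on the queries. They also showed that query release and agnostic learning have essentially the same complexity in the statistical query (SQ) model. With a lower bound of Feldman~\cite{Fel12}, this implies that efficient SQ algorithms cannot have error $o(1)$ on every conjunction. They called this the \emph{statistical query barrier}.

The barrier leaves two ways forward. Its height is $d^{\Omega(\log(1/\alpha))}$ for error $\alpha$, which is only a polynomial when $\alpha$ is 1\%. It also says nothing about mechanisms that work with the records directly. We close the first of these routes unconditionally, and the second under the hardness of learning parity with noise (LPN). Under that assumption, the answer to the question of Blum, Ligett and Roth is no for every nontrivial accuracy. Error $1/2$ is achieved by answering $1/2$ to every query, and no smaller constant is achievable in polynomial time.

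\subsection{Overview of our results}

We state the results informally here. Definitions appear in Section~\ref{sec:prelim}, and $\gamma>0$ denotes a small absolute constant. The main theorem is proved in Section~\ref{sec:privacy}.

\begin{itheorem}[Hardness of private release]
Fix $\alpha<1/2$, and assume that LPN with some constant noise rate is $2^{n^{1-\gamma/2}}$-hard. Then every differentially private mechanism that releases the monotone conjunctions with error $\alpha$ takes time at least $2^{(\log d)^{1+\gamma^2/8}}$.
\end{itheorem}

The summary may be an arbitrary data structure, and the time includes that of answering one query from it. The fastest known algorithm for LPN takes time $2^{O(n/\log n)}$~\cite{BKW03}, far more than the assumption excludes.

In Section~\ref{sec:sq} we raise the statistical query barrier itself.

\begin{itheorem}[The barrier at constant error]
An algorithm that releases the monotone conjunctions with error $\alpha\in[2^{-\sqrt d},0.49]$, using $q$ statistical queries of tolerance $\tau$, has $q/\tau^2\ge(1/\alpha)^{(\log d)^{1+\gamma}}$.
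\end{itheorem}

The previous bound was $(1/\alpha)^{\Omega(\log d)}$. The new one is superpolynomial for constant $\alpha$, and it also improves the exponent for $\alpha=1/\poly(d)$. The same section treats learning.

\begin{itheorem}[Agnostic learning]
Fix $\eta>0$, and suppose that some monotone conjunction has error at most $\eta$. Finding any hypothesis of error at most $1/2-\eta$ has superpolynomial SQ complexity. Under the assumption above, it also takes superpolynomial time.
\end{itheorem}

All three theorems rest on a construction given in Section~\ref{sec:trace}.

\begin{itheorem}[Inner product as a disjunction]
There are maps $x\mapsto A(x)$ and $y\mapsto B(y)$ from $\F^n$ to subsets of a universe of size $2^{O(n^{1-\gamma})}$ such that, for 99\% of the pairs $(x,y)$, the sets $A(x)$ and $B(y)$ intersect if and only if $\ip xy=1$.
\end{itheorem}

Our results have limits. The constant $\gamma$ is very small, and we have not tried to optimize it. The lower bounds are quasi-polynomial, while the known algorithms take time $2^{d^{\Omega(1)}}$. The hard conjunctions have unbounded width, so we do not settle how many records an efficient mechanism needs for conjunctions of a fixed width.

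\paragraph{Our techniques.}
The known lower bounds write a hard function, such as a parity, as a signed sum of many conjunctions. The error they tolerate shrinks with the number of summands. For error close to $1/2$, a \emph{single} conjunction or disjunction must compute the hard function. Think of a coordinate of the record as a short certificate that $\ip xy=1$, checked separately against $x$ and against $y$. A certificate that is never wrong covers at most a $2^{-n}$ fraction of the pairs. Ours are often wrong, but their mistakes all fall on the same small set of pairs.

Cut $x$ and $y$ into $k$ blocks, and suppose that the inner product of a pair of blocks can be certified at unit cost. About half of the $k$ block products equal~$1$. A prover who certifies nearly $k/2$ ones has therefore also shown that almost all the other products are~$0$. This gives all $k$ values, up to a few errors, at half price. One error is enough to ruin their sum, so the errors must be corrected. A low-degree extension of the blocks does this, but it doubles their number and cancels the saving.

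The main observation is that only the \emph{uncertified} blocks can be wrong, so only they need to be extended. This creates $k/2$ new blocks, which are again handled at half price, for a total cost of $k/2+k/4$. The new blocks are inner products too, so the saving can be applied recursively. Over $\F$ the suitable codes have small distance. We therefore use a sharper form of the counting step, and obtain the factor $8/9$ in place of $3/4$.

The hardness of private release uses the construction twice. The first use makes LPN decryption a disjunction. The second gives a large family of queries on which some users have a fixed answer and others have pairwise independent answers, in such a way that a single query does not reveal which users are which. An accurate summary must then be correlated with a user of the second kind, and this correlation violates privacy.

\subsection{Related Work}

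\paragraph{Algorithms for releasing conjunctions.}
The average-case mechanism of~\cite{GHRU11} was improved in~\cite{CKKL12,FK14}. For worst-case error, Thaler, Ullman and Vadhan~\cite{TUV12} release conjunctions of width $k$ in time $d^{O(\sqrt k)}$. Other trade-offs between time and the number of records appear in~\cite{CTUW14,DNT14}. Our hard queries are far from any product distribution, so they do not conflict with the average-case results.

\paragraph{Hardness results in privacy.}
Dwork et al.~\cite{DNRRV09} connected private release to traitor tracing. The resulting lower bounds~\cite{Ull13,KMUZ16,KMUW18} apply to query classes designed to run a decryption algorithm. The lower bound of Ullman and Vadhan~\cite{UV11} applies to conjunctions, but only when the output is synthetic data. Our reduction belongs to the first line of work. Its hybrid argument over users follows the linear tracing of~\cite{BSW06,KMUZ16}. Encrypting a table entry by entry and revealing only selected keys is the method of Sahai and Seyalioglu~\cite{SS10}, which also underlies~\cite{KMUW18}.

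\paragraph{Agnostic learning of conjunctions.}
The fastest published algorithms take time $2^{\tilde O(d^{1/3})}$~\cite{DKR25,CPS25}. Diakonikolas, Kane and Ren~\cite{DKR25} identify Feldman's bound~\cite{Fel12} as the strongest known in the SQ model. Exponential bounds are known for correlational queries~\cite{GKK20}, but~\cite{DKR25} shows that general statistical queries are more powerful. Hardness of learning DNFs or juntas~\cite{DS16,DV21,Var26} implies hardness of agnostically learning conjunctions with vanishing excess error. For constant error, NP-hardness is known when the hypothesis must be a conjunction or a halfspace~\cite{FGKP09,FGRW12}.

\paragraph{Arthur--Merlin communication.}
We use the model in which an Arthur--Merlin protocol is a distribution over nondeterministic protocols (see~\cite{GPW16}). Aaronson and Wigderson~\cite{AW09} used low-degree extensions to give a \emph{Merlin--Arthur} protocol of cost $\tilde O(\sqrt n)$ for inner product. Moving the coins before the proof squares this cost, and we know of no earlier $o(n)$ bound in our model. We borrow their use of low-degree extensions. The idea of certifying zeros by exhibiting the expected number of ones comes from Feigenbaum and Fortnow~\cite{FF93} and Bogdanov and Trevisan~\cite{BT06}.

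\section{Preliminaries}\label{sec:prelim}

Logarithms are to base two, and we identify $\F$ with $\{0,1\}$.

\paragraph{Differential privacy and query release.}
A database is a tuple $D\in(\{0,1\}^d)^N$. A randomized map $\cM$ is \emph{$(\epsilon,\delta)$-differentially private} if $\Pr[\cM(D)\in R]\le e^\epsilon\Pr[\cM(D')\in R]+\delta$ for every set $R$ and all $D,D'$ that differ in one record. For $S\subseteq[d]$, let $\mathrm{AND}_S(x)=\bigwedge_{i\in S}x_i$ and $\mathrm{OR}_S(x)=\bigvee_{i\in S}x_i$. The value of a query on a database or a distribution is its average value on a record.

\begin{definition}
A \emph{release mechanism} consists of a randomized circuit $\cM$, which maps a database to a summary, and a circuit $\Eval$, which maps a summary and a set $S$ to a number. Its \emph{size} is the total size of the two circuits, including input gates. It is private if $\cM$ is. It has \emph{error $\alpha$} if, for every $D$ and $S$,
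\[
\Pr\bigl[\,|\Eval(\cM(D),S)-\mathrm{AND}_S(D)|\le\alpha\,\bigr]\ge2/3.
\]
\end{definition}

We do not require all answers to be accurate simultaneously, which only strengthens the lower bounds. A polynomial-time algorithm that works with $\poly(d)$ records gives a mechanism of size $\poly(d)$. Complementing every attribute turns a mechanism for conjunctions into one for disjunctions, and we pass freely between the two.

\paragraph{Statistical queries and agnostic learning.}
An SQ algorithm~\cite{Kea98} accesses a distribution $D$ by adaptively choosing functions $\phi$ with values in $[0,1]$. For each one it receives an arbitrary number within $\tau$ of $\E_D\phi$, where $\tau$ is the \emph{tolerance}. It \emph{releases conjunctions with error $\alpha$} if, for every $D$ and every valid way of answering, with probability at least $2/3$ it outputs numbers $a_S$ with $|a_S-\mathrm{AND}_S(D)|\le\alpha$ for all $S$.

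An \emph{$\eta$-weak agnostic learner} has access to a distribution on $\{0,1\}^d\times\{0,1\}$ on which some monotone conjunction has error at most $\eta$. With probability at least $2/3$ it must output a hypothesis, of any form, with error at most $1/2-\eta$. When the learner is a circuit that reads random examples, its size includes the cost of evaluating the hypothesis.

For $f\colon\F^n\to[-1,1]$ let $\hat f(y)=\E_x[f(x)(-1)^{\ip xy}]$. Parseval's identity gives $\sum_y\hat f(y)^2\le1$.

\paragraph{Learning parity with noise.}
An LPN sample with secret $z\in\F^n$ and noise rate $\rho$ is a pair $(a,\ip az+e)$, where $a\in\F^n$ is uniform and $e=1$ with probability $\rho$.

\begin{definition}
The assumption $\LPN(\zeta)$ states that there is a constant $\rho\in(0,1/2)$ for which the following holds for all large $n$, with $s=2^{n^{1-\zeta}}$. No circuit of size $s$ distinguishes independent LPN samples with a common uniform secret from uniform strings with advantage more than $1/s$.
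\end{definition}

\paragraph{Codes.}
We need two facts. The first is standard for Reed--Muller codes.

\begin{fact}\label{fact:rm}
A nonzero function $\F^m\to\F$ of degree at most $m-r$ is nonzero on at least $2^r$ points. Every function on the points of Hamming weight at most $h$ extends uniquely to a function on $\F^m$ of degree at most $h$.
\end{fact}

For a linear code $V$, let $V^{*2}$ be the span of the coordinatewise products of pairs of its codewords.

\begin{theorem}[Randriambololona~\cite{Ran13}]\label{thm:ran}
There is a constant $c_0\in(0,1]$ such that, for infinitely many $L$, some linear code $V\subseteq\F^L$ has dimension at least $c_0L$ while $V^{*2}$ has minimum distance at least $c_0L$.
\end{theorem}

\section{Certifying the Trace of a Matrix}\label{sec:trace}

The inner product $\ip xy$ is the trace of the matrix $xy^\T$. We give the construction for the trace of an arbitrary matrix, because Section~\ref{sec:privacy} needs this generality.

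\begin{definition}
A \emph{certificate} for $k\times k$ matrices $Z$ over $\F$ is a list of equations $u^\T Zv=b$, with $u,v\in\F^k$ and $b\in\F$, together with a \emph{label} in $\F$. Its \emph{width} is the number of equations. A family of certificates is \emph{correct on $Z$} if $Z$ satisfies at least one of them, and every one that $Z$ satisfies has label $\tr Z$.

A \emph{$(k,w,s,\eta)$-scheme} is a random family of at most $2^s$ certificates, each of width at most $w$, that for every fixed $Z$ is correct on $Z$ with probability at least $1-\eta$.
\end{definition}

Listing the diagonal of $Z$ gives a $(k,k,k,0)$-scheme. Allowing a small error saves a polynomial factor.

\begin{theorem}\label{thm:scheme}
There is a constant $\gamma\in(0,1/4]$ such that, for all $k\ge1$ and $\eta\in(0,1/2]$, there is a $(k,w,w,\eta)$-scheme with $w=O(k^{1-\gamma}\log(1/\eta))$.
\end{theorem}

For the rest of the paper, $\gamma$ is this constant. We first save a constant factor in the width, and then recurse.

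\subsection{Saving a Constant Factor}

The first lemma shows how to learn a vector almost exactly while checking only two thirds of it. Fix integers $L\ge8$ and $t\ge1$. Let $a=\lceil2L/3\rceil$ and $p=\binom La2^{-L}$. A \emph{guess list} with parameters $(L,t)$ consists of $\lceil t/p\rceil$ independent uniform vectors in $\F^L$. A \emph{proposal} is a pair $(g,I)$, where $g$ is in the list and $I\subseteq[L]$ has size $a$. It is \emph{valid} for $z\in\F^L$ if $z$ and $g$ agree on $I$. Its \emph{estimate} is the vector that agrees with $g$ on $I$ and disagrees with $g$ everywhere else.

\begin{lemma}\label{lem:guess}
For every $z\in\F^L$, the following hold with probability at least $1-2^{2-t}$.
\begin{enumerate}
\item \emph{(Existence)} Some proposal is valid for $z$.
\item \emph{(Accuracy)} The estimate of every valid proposal differs from $z$ in fewer than $2t$ positions.
\item \emph{(Number)} At most $L^{3t}$ proposals are valid for $z$.
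\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=\lceil t/p\rceil$, so that $t\le Mp\le t+1\le2^t$. A guess agrees with $z$ in exactly $a$ positions with probability $p$. Hence the first item fails with probability at most $(1-p)^M\le2^{-t}$.

For $i\ge a$ we have $\binom L{i+1}\le\frac12\binom Li$. So a guess has exactly $a+j$ agreements with probability at most $p2^{-j}$. Such a guess gives $\binom{a+j}{j}\le L^j$ valid proposals, and each of their estimates is wrong in exactly $j$ positions. The probability that some guess has $j\ge2t$ is at most $Mp\,2^{1-2t}\le2^{1-t}$. This gives the second item.

The expected number of guesses with at least $a$ agreements is at most $2Mp\le2^{t+1}$. By Markov's inequality, with probability at least $1-2^{-t}$ there are at most $2^{2t+1}\le L^t$ of them. If also every guess has $j<2t$, the third item follows.
\end{proof}

We now describe the low-degree extension. Let $m$ be a large integer, $r=\lceil m^{1/3}\rceil$ and $h=\lfloor(m-r)/2\rfloor$. Let $H\subseteq\F^m$ be the set of points of weight at most $h$, and let $H^c$ be its complement. Since $r=o(\sqrt m)$, we have $|H|=(1/2-o(1))2^m$. Put $k=3|H|$, and note that $k\le2^{m+1}$.

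For $\beta\in H$, let $f_\beta$ be the function of degree at most $h$ that is $1$ at $\beta$ and $0$ on the rest of $H$. For each $J\subseteq[k]$ of size $|H|$, fix a bijection $\beta_J\colon J\to H$. For $\xi\in\F^m$ define
\[
u_{J,\xi}=\sum_{i\in J}f_{\beta_J(i)}(\xi)\,e_i\in\F^k,
\qquad
P_J(\xi)=u_{J,\xi}^\T\,Z\,u_{J,\xi},
\]
where $e_i$ is the $i$th unit vector. For every matrix $Z$,
\begin{equation}\label{eq:ext}
\deg P_J\le2h\le m-r
\qquad\text{and}\qquad
P_J(\beta_J(i))=Z_{ii}\quad\text{for all }i\in J.
\end{equation}

\begin{algorithm}[ht]
\caption{A family of certificates of width $(8/9+o(1))k$}\label{alg:gadget}
Draw a guess list with parameters $(k,m)$. Independently, draw a guess list with parameters $(|H^c|,4m^2)$, with positions indexed by $H^c$. For each proposal $(g,I)$ from the first list and each proposal $(g',I')$ from the second, put $J=[k]\setminus I$ and include the following certificate.
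\begin{itemize}
\item \textbf{Equations.} $Z_{ii}=g_i$ for $i\in I$, and $P_J(\xi)=g'_\xi$ for $\xi\in I'$.
\item \textbf{Label.} Define $\tilde P\colon\F^m\to\F$ as follows. On $H$, copy the estimate of $(g,I)$ on $J$ through $\beta_J$. On $H^c$, use the estimate of $(g',I')$. Let $P^*$ be a function of degree at most $m-r$ nearest to $\tilde P$. The label is $\sum_{i\in I}g_i+\sum_{\beta\in H}P^*(\beta)$.
\end{itemize}
\end{algorithm}

\begin{lemma}\label{lem:gadget}
For every $\eta>0$ there are $k$ and $s$ for which a $(k,0.9k,s,\eta)$-scheme exists.
\end{lemma}

\begin{proof}
We use Algorithm~\ref{alg:gadget} with $m$ large. We have $|I|=2|H|$ and $|J|=|H|$, and all the equations have the permitted form. The width is $2|H|+\lceil2|H^c|/3\rceil=(8/9+o(1))k$. The number of certificates is bounded in terms of $m$.

Fix $Z$. Except with probability $2^{2-m}$, the conclusions of Lemma~\ref{lem:guess} hold for the first list and the diagonal of $Z$. Fix such a first list. Its valid proposals give at most $k^{3m}\le2^{3m(m+1)}$ sets $J$. For each of these sets, apply Lemma~\ref{lem:guess} to the second list and the vector $(P_J(\xi))_{\xi\in H^c}$. All these applications succeed except with probability $2^{3m(m+1)}\cdot2^{2-4m^2}$. The total failure probability tends to zero with $m$.

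Suppose that nothing fails. A certificate is satisfied exactly when both of its proposals are valid, so some certificate is satisfied. For any satisfied certificate, \eqref{eq:ext} and the accuracy of the two estimates show that $\tilde P$ differs from $P_J$ on fewer than $2m+8m^2<2^{r-1}$ points. By Fact~\ref{fact:rm}, $P^*=P_J$. The label is therefore $\sum_{i\in I}Z_{ii}+\sum_{i\in J}Z_{ii}=\tr Z$.
\end{proof}

\subsection{Saving a Polynomial Factor}

Let $Z$ be a $k\ell\times k\ell$ matrix, viewed as a $k\times k$ array of $\ell\times\ell$ blocks $Z^{ij}$. Let $\bar Z$ be the $k\times k$ matrix with entries $\tr Z^{ij}$. For $u,v\in\F^k$, let $Z[u,v]=\sum_{i,j}u_iv_jZ^{ij}$. Then
\begin{equation}\label{eq:blocks}
\tr\bar Z=\tr Z,\qquad
u^\T\bar Zv=\tr Z[u,v],\qquad
u'^{\,\T}Z[u,v]\,v'=(u\otimes u')^\T Z\,(v\otimes v').
\end{equation}
The last identity shows that a certificate applied to $Z[u,v]$ is a list of permitted equations in $Z$.

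\begin{lemma}[Composition]\label{lem:compose}
A $(k,w,s,\eta)$-scheme and an $(\ell,w',s',\eta')$-scheme yield a $(k\ell,\,ww',\,s+ws',\,\eta+4^k\eta')$-scheme.
\end{lemma}

\begin{proof}
Draw families $\cC$ and $\cC'$ from the two schemes. To form a new certificate, take $C\in\cC$ and keep its label. Replace each of its equations $u^\T\bar Zv=b$ by some member of $\cC'$ with label $b$, applied to $Z[u,v]$. The bounds on the width and the number of certificates are immediate.

Except with probability $\eta+4^k\eta'$, the family $\cC$ is correct on $\bar Z$ and $\cC'$ is correct on all $4^k$ matrices $Z[u,v]$. In that case, by~\eqref{eq:blocks}, $Z$ satisfies some certificate formed from $C$ if and only if $\bar Z$ satisfies $C$. So the new family is correct on $Z$.
\end{proof}

\begin{corollary}\label{cor:anyfactor}
For all $\kappa,\eta>0$ there are $k$ and $s$ for which a $(k,\kappa k,s,\eta)$-scheme exists.
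\end{corollary}

\begin{proof}
We prove this for $\kappa=0.9^j$ and all $\eta$, by induction on $j$. The case $j=1$ is Lemma~\ref{lem:gadget}. For the step, take a scheme from Lemma~\ref{lem:gadget} with error $\eta/2$, say for $k\times k$ matrices. Compose it with a scheme for $j-1$ that has error $4^{-k}\eta/2$.
\end{proof}

In this induction the inner schemes grow quickly, because their error must be small. The next lemma reduces the error as far as we like while losing only the fixed factor $1/c_0$. Put $\eta_0=2^{-10/c_0}$.

\begin{lemma}[Error reduction]\label{lem:reduce}
Let $V\subseteq\F^L$ be a code from Theorem~\ref{thm:ran}, of dimension $k$. An $(\ell,w,s,\eta_0)$-scheme yields a $(k\ell,\,Lw,\,L(s+1),\,2^{-L})$-scheme.
\end{lemma}

\begin{proof}
After permuting coordinates, $V$ has a generator matrix whose columns $u_1,\dots,u_L\in\F^k$ satisfy $u_i=e_i$ for $i\le k$. By~\eqref{eq:blocks}, the word
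\[
z=\bigl(\tr Z[u_i,u_i]\bigr)_{i\le L}=\bigl(u_i^\T\bar Zu_i\bigr)_{i\le L}
\]
is a linear combination of products of pairs of rows of this generator matrix. So $z\in V^{*2}$, and its first $k$ coordinates sum to $\tr Z$.

Draw independent families $\cC_1,\dots,\cC_L$ from the given scheme. To form a new certificate, omit at most $c_0L/5$ indices, and for each remaining $i$ apply some member of $\cC_i$ to $Z[u_i,u_i]$. The labels of these members form a word, with zeros at the omitted indices. Take a nearest word of $V^{*2}$, and let the new label be the sum of its first $k$ coordinates. There are at most $(2^s+1)^L$ such certificates.

Except with probability $2^L\eta_0^{c_0L/5}=2^{-L}$, the family $\cC_i$ is correct on $Z[u_i,u_i]$ for all but at most $c_0L/5$ indices. Omitting those indices gives a satisfied certificate. The word of any satisfied certificate is within distance $2c_0L/5$ of $z$, so it decodes to $z$.
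\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
By Corollary~\ref{cor:anyfactor}, fix a $(k_0,\,c_0k_0/2,\,s_0,\,\eta_0/2)$-scheme. Then fix a code from Theorem~\ref{thm:ran}, of length $L$ and dimension $k_1\ge16$, with $4^{k_0}2^{-L}\le\eta_0/2$. Let $K=k_0k_1$, so that $(c_0k_0/2)L\le K/2$.

Given an $(\ell,w,s,\eta_0)$-scheme, apply Lemma~\ref{lem:reduce}, and use the result as the second scheme in Lemma~\ref{lem:compose}, with the fixed scheme as the first. We obtain a scheme with parameters
\[
\bigl(K\ell,\ (K/2)w,\ s_0+(K/2)(s+1),\ \eta_0\bigr).
\]
Start from the trivial $(1,1,1,0)$-scheme and repeat this $j$ times. The result is a scheme for $K^j\times K^j$ matrices with error $\eta_0$ and $w,s=O((K/2)^j)$. Put $\gamma=1/\log K\le1/4$. Padding matrices with zeros gives, for every $k$, a scheme with error $\eta_0$ and $w,s=O(k^{1-\gamma})$.

To reach error $\eta$, draw $R=2\lceil\log(1/\eta)\rceil+1$ independent families. A new certificate joins one member from each of a majority of the families. These members must share a label, which becomes the new label. The new family is correct on $Z$ whenever a majority of the $R$ families are. This fails with probability at most $2^R\eta_0^{R/2}\le\eta$.
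\end{proof}

\subsection{Inner Product as a Disjunction}

\begin{corollary}\label{cor:ip}
For all $n\ge1$ and $\eta\in(0,1/2]$ there are an integer $w=O(n^{1-\gamma}\log(1/\eta))$, a set $\Pi$ of at most $4^w$ elements with labels in $\F$, and maps $A,B\colon\F^n\to2^\Pi$ with the following property. For all but an $\eta$ fraction of the pairs $(x,y)$,
\begin{equation}\label{eq:good}
A(x)\cap B(y)\text{ is nonempty, and all its elements have label }\ip xy.
\end{equation}
The maps are computed by circuits of size $\poly(2^w,n)$.
\end{corollary}

\begin{proof}
Draw a family from Theorem~\ref{thm:scheme}, and pad each certificate to width exactly $w$ with the equation $0=0$. Let $\Pi$ consist of the pairs $(C,\beta)$ with $C$ in the family and $\beta\in\F^w$, labeled as $C$ is. If $C$ has equations $u_j^\T Zv_j=b_j$, define
\[
(C,\beta)\in A(x)\iff\ip{u_j}{x}\beta_j=b_j\text{ for all }j,
\qquad
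(C,\beta)\in B(y)\iff\ip{v_j}{y}=\beta_j\text{ for all }j.
\]
Then $xy^\T$ satisfies $C$ if and only if $(C,\beta)\in A(x)\cap B(y)$ for some $\beta$. So~\eqref{eq:good} holds whenever the family is correct on $xy^\T$. By averaging, some fixed family works for all but an $\eta$ fraction of the pairs.
\end{proof}

Keeping only the elements of label $1$ gives Informal Theorem~1.4. If the family is left random, the proof gives an Arthur--Merlin protocol of cost $O(n^{1-\gamma})$ for inner product on all inputs.

\section{Hardness of privacy-preserving query release}\label{sec:privacy}

\begin{theorem}\label{thm:privacy}
Assume $\LPN(\gamma/2)$, and fix $\alpha\in[0,1/2)$. For all sufficiently large $d$ and all $N$, no release mechanism of size at most $2^{(\log d)^{1+\gamma^2/8}}$ for $N$ records in $\{0,1\}^d$ has error $\alpha$ and is $(\epsilon,\delta)$-differentially private with $\epsilon\le\log d$ and $\delta\le1/(32N)$.
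\end{theorem}

\subsection{Decrypting with a disjunction}

Let $\rho$ be the noise rate in the assumption. To encrypt a bit $b$ under a key $z\in\F^n$, draw $r$ LPN samples and add $b$ to each:
\[
\Enc_z(b)=(a_j,c_j)_{j\le r},\qquad c_j=\ip{a_j}{z}+e_j+b.
\]
If the samples are replaced by uniform strings, the ciphertext becomes uniform whatever $b$ is.

\begin{lemma}\label{lem:enc}
For all $n$ and $\eta\in(0,1/2]$ there are $r=O(\log(1/\eta))$, a dimension $d_1$ with $\log d_1=O(n^{1-\gamma}\log^2(1/\eta))$, a map $\Row$ from ciphertexts to $\{0,1\}^{d_1}$, and a map $\Key$ from keys to subsets of $[d_1]$, such that for each $b\in\{0,1\}$ and a uniform key $z$,
\[
\Pr\bigl[\mathrm{OR}_{\Key(z)}\bigl(\Row(\Enc_z(b))\bigr)\ne b\bigr]\le\eta.
\]
Both maps are computed by circuits of size $\poly(d_1,n)$.
\end{lemma}

\begin{proof}
Choose $r$ odd so that the majority of $e_1,\dots,e_r$ is $1$ with probability at most $\eta/2$. Apply Corollary~\ref{cor:ip} with error $\eta/(2r)$. Index the coordinates by $\Pi^r$, padded with zeros to $d_1=4^{wr}$. Let $\Key(z)=B(z)^r$. Set coordinate $(\pi_1,\dots,\pi_r)$ of $\Row((a_j,c_j)_j)$ to $1$ if $\pi_j\in A(a_j)$ for all $j$ and the majority of the bits $c_j+\mathrm{label}(\pi_j)$ is $1$.

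With probability at least $1-\eta/2$, all $r$ pairs $(a_j,z)$ satisfy~\eqref{eq:good}. In that case the disjunction equals the majority of the bits $e_j+b$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:privacy}}

Let $\lambda=(\log d)^{1+\gamma^2/8}$. Suppose that $(\cM,\Eval)$ is a private mechanism of size at most $2^\lambda$ that answers disjunctions with error $\alpha$. In particular $N\le2^\lambda$. Asymptotic notation refers to $d\to\infty$ with $\alpha$ fixed.

\paragraph{Parameters.}
Put
\[
\eta=\frac{1/2-\alpha}{300},\qquad
k=\lceil\lambda^{\gamma/8}\rceil,\qquad
\ell=\lceil5\lambda/k\rceil,\qquad
n=\lceil\lambda^{1+2\gamma/3}\rceil.
\]
Since $\gamma\le1/4$, we have
\begin{equation}\label{eq:n}
n^{1-\gamma/2}=\omega(\lambda)\qquad\text{and}\qquad n^{1-\gamma}=O(\lambda^{1-\gamma/3}).
\end{equation}
By Theorem~\ref{thm:scheme} and averaging, fix a family $\cC$ of at most $2^w$ certificates that is correct on all but an $\eta$ fraction of the $k\times k$ matrices. Here $w=O(k^{1-\gamma})$, and we pad each certificate to width exactly $w$. Apply Lemma~\ref{lem:enc} with key length $n$ and error $\eta2^{-w}$.

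A \emph{slot} is a pair $(C,\theta)$, where $C\in\cC$ has label $1$ and $\theta=(\theta_1,\dots,\theta_w)\in(\F^\ell)^w$. A record has a block of $d_1$ attributes for each slot. The logarithm of the number of attributes is at most
\[
w+w\ell+O(n^{1-\gamma}w^2)=O(\lambda^{1-\gamma^2/8})+O(\lambda^{1-\gamma/12})=o(\log d).
\]
We can therefore pad the records with zeros to length $d$.

\paragraph{The database and the query.}
Algorithm~\ref{alg:exp} describes an experiment in which each user has a \emph{type} in $\{0,1,*\}$. Throughout, the equations of a certificate $C$ are written $u_j^\T Zv_j=b_j$ for $j\le w$.

\begin{algorithm}[ht]
\caption{The experiment for given types of the users $1,\dots,N$}\label{alg:exp}
\begin{enumerate}
\item Draw an independent uniform key for each slot.
\item For each user $i$, independently draw $X_i\in\F^{k\times k}$ and $W_i\in\F^{k\times\ell}$. For type $b\in\{0,1\}$, $X_i$ is uniform subject to $\tr X_i=b$, and $W_i=0$. For type $*$, both matrices are uniform.
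\item The plaintext of user $i$ in slot $(C,\theta)$ is $1$ if $u_j^\T X_iv_j+u_j^\T W_i\theta_j=b_j$ for all $j$, and $0$ otherwise. Encrypt it under the key of the slot, apply $\Row$, and store the result in that block of record $i$. Call the database $D$.
\item Draw a uniform $Y\in\F^{k\times\ell}$. For each $C$ of label $1$, say that $Y$ \emph{selects} the slot $(C,(Y^\T v_1,\dots,Y^\T v_w))$. In the block of each selected slot take the attributes $\Key(z)$, where $z$ is the key of that slot. Let $S_Y$ be the set of all these attributes.
\item Let $h(Y)=1$ if $\Eval(\cM(D),S_Y)>1/2$, and $h(Y)=0$ otherwise.
\end{enumerate}
\end{algorithm}

Write $Z_i=X_i+W_iY^\T$. The construction has one essential property:
\begin{equation}\label{eq:plain}
\text{the plaintext of user $i$ in the selected slot of $C$ is $1$ if and only if $Z_i$ satisfies $C$.}
\end{equation}

\begin{claim}[Accuracy]\label{clm:acc}
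If every user has type $b\in\{0,1\}$, then $\Pr[h(Y)=b]\ge2/3-1/100$.
\end{claim}

\begin{proof}
The matrix $Z_i=X_i$ is uniform among those of trace $b$, so $\cC$ is correct on it with probability at least $1-2\eta$. The keys are independent of $Y$ and of the plaintexts. Hence, with probability at least $1-\eta$, the disjunctions of Lemma~\ref{lem:enc} return the plaintexts of user $i$ in all of the at most $2^w$ selected slots. When both events occur, \eqref{eq:plain} shows that $\mathrm{OR}_{S_Y}$ equals $b$ on record $i$.

It follows that $\E|\mathrm{OR}_{S_Y}(D)-b|\le3\eta$. By Markov's inequality, $|\mathrm{OR}_{S_Y}(D)-b|<1/2-\alpha$ with probability at least $99/100$. If this holds and the answer of the mechanism has error at most $\alpha$, then $h(Y)=b$.
\end{proof}

The \emph{ideal experiment} is the same as Algorithm~\ref{alg:exp}, except that every ciphertext in a slot not selected by $Y$ is replaced by a uniform string before $\Row$ is applied.

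\begin{claim}[Simulation]\label{clm:sim}
For all types and all $i$, the distributions of the pair $(h(Y),\tr Z_i)$ in the real and ideal experiments are within statistical distance $2^{-\omega(\lambda)}$.
\end{claim}

\begin{proof}
Order the slots, of which there are at most $d$. In hybrid $j$, make the replacement in those of the first $j$ slots that $Y$ does not select. Fix an event concerning the pair. We distinguish LPN samples from uniform strings with the same advantage that this event has in distinguishing hybrids $j-1$ and $j$.

The distinguisher draws $Y$, the users' matrices, and the keys of all slots other than the $j$th. If $Y$ selects slot $j$, the two hybrids coincide, and it ignores its input. Otherwise it forms the $N$ ciphertexts in slot $j$ by adding the plaintexts to $Nr$ input samples. The key of that slot is needed nowhere else. It then completes the experiment and tests the event. LPN samples give hybrid $j-1$, and uniform strings give hybrid $j$.

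With its random choices fixed in the best way, the distinguisher is a circuit of size $2^{O(\lambda)}$. By~\eqref{eq:n} and $\LPN(\gamma/2)$, its advantage is $2^{-\omega(\lambda)}$. Summing over the at most $d\le2^\lambda$ hybrids proves the claim.
\end{proof}

In the next claim, $\tr Z_i$ is read as the integer $0$ or $1$.

\begin{claim}[Correlation]\label{clm:corr}
There is an $i\in[N]$ such that, in the real experiment with types $(1^{i-1},*,0^{N-i})$,
\[
\E\bigl[h(Y)\,(2\tr Z_i-1)\bigr]\ge\frac1{8N}.
\]
\end{claim}

\begin{proof}
Let $p_i=\Pr[h(Y)=1]$ in the ideal experiment with types $(1^i,0^{N-i})$. Claims~\ref{clm:acc} and~\ref{clm:sim} give $p_N-p_0\ge0.3$. Choose $i$ with $p_i-p_{i-1}\ge0.3/N$.

By~\eqref{eq:plain}, the database and query in the ideal experiment are generated from $(Y,Z_1,\dots,Z_N)$ and independent randomness, by a procedure that does not depend on the types. The variables $Y,Z_1,\dots,Z_N$ are independent. For a user of type $b$, the matrix $Z_i$ is uniform among those of trace $b$. For a user of type $*$, it is uniform among all matrices, because $X_i$ is. So conditioning a user of type $*$ on $\tr Z_i=b$ gives exactly the ideal experiment in which that user has type $b$.

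The expectation in the claim is therefore $(p_i-p_{i-1})/2\ge0.15/N$ in the ideal experiment. By Claim~\ref{clm:sim}, it changes by only $2^{-\omega(\lambda)}=o(1/N)$ in the real one.
\end{proof}

\paragraph{Contradicting privacy.}
Fix $i$ and the types from Claim~\ref{clm:corr}. Once the keys and a summary are fixed, $h$ is a function on $\F^{k\times\ell}$. Consider the statistic
\[
\Gamma=\E_Y\bigl[h(Y)\,(2\tr(X_i+W_iY^\T)-1)\bigr].
\]
If the summary is $\cM(D)$, then $\E\Gamma\ge1/(8N)$. Since $\Gamma\le1$, we get $\Pr[\Gamma\ge1/(16N)]\ge1/(16N)$.

Now let $D'$ be $D$ with record $i$ replaced by zeros, and let the summary be $\cM(D')$. Then $h$ is independent of the uniform matrix $W_i$. Since $\tr(W_iY^\T)$ is the inner product of $W_i$ and $Y$ as vectors in $\F^{k\ell}$, we have $|\Gamma|=|\hat h(W_i)|$. Parseval's identity gives $\E\Gamma^2\le2^{-k\ell}$, and so $\Pr[\Gamma\ge1/(16N)]\le256N^22^{-k\ell}$.

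Condition on the keys, the users' matrices and $D$. The event $\Gamma\ge1/(16N)$ is then a fixed set of summaries, and $D,D'$ differ in one record. Applying differential privacy and removing the conditioning, we obtain
\[
\frac1{16N}\le e^\epsilon\cdot256N^22^{-k\ell}+\frac1{32N}.
\]
Thus $2^{k\ell}\le2^{13}e^\epsilon N^3$. This is impossible for large $d$, because $k\ell\ge5\lambda$, $N\le2^\lambda$ and $\epsilon=o(\lambda)$. \qed

\section{The statistical query barrier and agnostic learning}\label{sec:sq}

Corollary~\ref{cor:ip} lets us transfer the standard SQ lower bound for parities~\cite{Kea98,BFJKMR94} to conjunctions.

\begin{theorem}\label{thm:sq}
Fix $\alpha_0<1/2$. For all sufficiently large $d$ and all $\alpha\in[2^{-\sqrt d},\alpha_0]$, an algorithm that releases conjunctions with error $\alpha$ using $q$ statistical queries of tolerance $\tau$ satisfies
\[
q/\tau^2\ge(1/\alpha)^{(\log d)^{1+\gamma}}.
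\]
\end{theorem}

We first set up a construction that is also used for learning. Given a constant $\eta\in(0,1/2]$, apply Corollary~\ref{cor:ip} with $n$ as large as its bound allows subject to $|\Pi|\le\sqrt d$. Then
\[
n=\Omega\bigl((\log d)^{1/(1-\gamma)}\bigr)=\omega\bigl((\log d)^{1+\gamma}\bigr).
\]
Let $\psi(x)$ be the indicator vector of $\Pi\setminus A(x)$, and let $S(y)$ be the set of elements of label $1$ in $B(y)$. Whenever~\eqref{eq:good} holds,
\begin{equation}\label{eq:and}
\mathrm{AND}_{S(y)}(\psi(x))=1-\ip xy.
\end{equation}
Call $y$ \emph{good} if $y\ne0$ and~\eqref{eq:and} holds for all but a $2\eta$ fraction of the $x$. By Markov's inequality, at least $2^{n-1}-1\ge2^{n-2}$ vectors are good.

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
Choose $\eta$ so that $\vartheta=1/2-2\eta$ satisfies $\vartheta>\alpha_0$ and $\vartheta\ge1/4$. Let $t\ge1$ be the largest integer with $\vartheta^t>\alpha$. Then $\frac14\log(1/\alpha)\le t\le\sqrt d$. For $x=(x_1,\dots,x_t)\in\F^{nt}$, let $\Psi(x)$ be the concatenation of $\psi(x_1),\dots,\psi(x_t)$, padded to length $d$.

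Let $G$ be the set of tuples $y=(y_1,\dots,y_t)$ of good vectors. For $y\in G$ and $b\in\F$, let $D_{y,b}$ be the distribution of $\Psi(x)$ when $x$ is uniform subject to $\ip xy=b$. For any query $\phi$, writing $f=\phi\circ\Psi$, we have
\begin{equation}\label{eq:fourier}
\E_{D_{y,b}}\phi=\hat f(0)+(-1)^b\hat f(y).
\end{equation}
Take $\phi$ to be the conjunction that uses $S(y_j)$ in block $j$, for every $j$. Then $\hat f(y)$ is a product of $t$ factors, each at least $\vartheta$ by~\eqref{eq:and}. So the values of this conjunction on $D_{y,0}$ and $D_{y,1}$ differ by more than $2\alpha$, and no output is accurate for both.

Consider the oracle that returns $\hat f(0)$ whenever this is a valid answer, and the exact value otherwise. Fix the coins of the algorithm, and consider its run when every answer is $\hat f(0)$. By~\eqref{eq:fourier} and Parseval's identity, for all but $q/\tau^2$ tuples $y\in G$ this is its run on both $D_{y,0}$ and $D_{y,1}$. For these $y$ it fails on at least one of the two. Its success probability for uniform $y\in G$ and $b$ is thus at most $1/2+q/(2\tau^2|G|)$. Hence
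\[
q/\tau^2\ge|G|/3\ge2^{(n-2)t}/3\ge(1/\alpha)^{(n-2)/4}/3,
\]
which exceeds the stated bound for large $d$.
\end{proof}

\begin{remark}
The proof works for any constant success probability above $1/2$. Locally private protocols can be simulated by statistical queries with polynomial overhead~\cite{KLNRS11}. So, unconditionally, an $\epsilon$-locally private protocol with constant $\epsilon$ needs superpolynomially many users to release conjunctions with any fixed error below $1/2$.
\end{remark}

\begin{theorem}\label{thm:learn}
Fix $\eta\in(0,1/4)$, and let $d$ be sufficiently large.
\begin{enumerate}
\item An $\eta$-weak agnostic learner that makes $q$ statistical queries of tolerance $\tau$ has $q/\tau^2\ge2^{(\log d)^{1+\gamma}}$.
\item Assuming $\LPN(\gamma/2)$, no $\eta$-weak agnostic learner has size at most $2^{(\log d)^{1+\gamma^2/8}}$.
\end{enumerate}
\end{theorem}

\begin{proof}
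For the first part, use the construction above with $\eta/2$ in place of $\eta$. For good $y$, draw examples $(\psi(x),1-\ip xy)$ with $x$ uniform. By~\eqref{eq:and}, some conjunction has error at most $\eta$. The expectation of a query $\phi$ is
\[
\E_x\frac{\phi(\psi(x),1)+\phi(\psi(x),0)}2+\hat f(y),
\qquad\text{where }f(x)=\frac{\phi(\psi(x),1)-\phi(\psi(x),0)}2.
\]
Let the oracle return the first term whenever this is valid. For fixed coins, the learner then outputs the same hypothesis for all but $q/\tau^2$ good vectors. By Parseval's identity, one hypothesis has error at most $1/2-\eta$ for at most $1/\eta^2$ vectors. Hence $q/\tau^2+1/\eta^2\ge\frac23\,2^{n-2}$, which gives the bound.

For the second part, take $\lambda$ and $n$ as in Section~\ref{sec:privacy}, and apply Lemma~\ref{lem:enc} with error $\eta/100$. By~\eqref{eq:n}, $d_1\le d$. For a uniform key $z$, draw examples by choosing a uniform bit $b$, complementing $\Row(\Enc_z(b))$, and attaching the label $1-b$. For at least 99\% of the keys, $\mathrm{AND}_{\Key(z)}$ has error at most $\eta$.

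Run the learner on such examples, test its hypothesis on $O(1/\eta^2)$ fresh ones, and accept if the empirical error is at most $1/2-\eta/2$. When the examples are built from LPN samples, this accepts with probability at least $1/2$. When they are built from uniform strings, the labels are independent of the ciphertexts, and it accepts with probability at most $1/10$. A learner of size $2^\lambda$ thus gives a distinguisher of size $2^{O(\lambda)}$, contradicting $\LPN(\gamma/2)$ by~\eqref{eq:n}.
\end{proof}

We do not know the best exponent in Theorem~\ref{thm:scheme}. Any improvement would strengthen the lower bounds above and weaken the assumption they need.

\end{document}
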